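# A constructive Yau–Tian–Donaldson theorem for singular Fano varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a log Fano pair, with arbitrary klt singularities and automorphism group, is K-polystable if and only if it is uniformly Gibbs polystable. In that case its Kähler–Einstein volume form is the limit of explicit, algebraically defined random point configurations. We also show that the microscopic stability thresholds of any polarized klt pair converge to its δ-invariant. This confirms conjectures of Berman and of Andreasson–Berman–Svensson. An example shows that the word "uniformly" cannot be removed.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Large deviations of the determinant. 4. Uniform integrability. 5. Convergence of the thresholds. 6. Construction of the Kähler–Einstein metric. 7. A Gibbs stable pair without a Kähler–Einstein metric.

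## 1. Introduction

Given a Fano variety, one wants to know whether it carries a Kähler–Einstein metric and, if so, how to obtain the metric. The Yau–Tian–Donaldson conjecture answers the first question in terms of K-polystability. Li, Tian and Wang [LTW17] proved it for $\mathbb Q$-Fano varieties with admissible singularities, a condition which requires a log resolution with non-positive discrepancies. That restriction was removed in [LTW21, Li22, LXZ22], and the converse implication is due to Berman [Be16]. Recently Guo, Song and Sturm [GSS26] identified the metric completion with the variety.

These results do not express the metric in algebraic terms. Berman [Be13] conjectured a constructive version that does. In this paper we prove it, together with its extension to varieties with automorphisms.

Let $(X,\Delta)$ be an $n$-dimensional projective klt pair, with $\Delta$ an effective $\mathbb Q$-divisor, and let $L$ be an ample $\mathbb Q$-line bundle. When $kL$ is Cartier, choose a basis $s_1,\dots,s_N$ of $V_k=H^0(X,kL)$ and put
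$$D_k(x_1,\dots,x_N)=\det(s_a(x_i)),\qquad \gamma_k=\operatorname{lct}\big(X^N,\Delta_N;\tfrac1k\operatorname{div}D_k\big),$$
where $\Delta_N=\sum_i \mathrm{pr}_i^*\Delta$. Write $\delta_N=\frac1N\sum_i\delta_{x_i}$ for the empirical measure of a configuration.

For a log Fano pair we take $L=-(K_X+\Delta)$. Then $\nu_k=|D_k|^{-2/k}$ is a measure on $X^N$, and it is finite exactly when $\gamma_k>1$. If $\mathbb G=\operatorname{Aut}^0(X,\Delta)$ is reductive, let $\gamma_k^{\mathbb G}$ be the same threshold computed on the GIT semistable locus of $X^N$.

**Definition 1.1** ([Be13, ABS25]). A log Fano pair is *Gibbs stable* if $\gamma_k>1$ for all large $k$, and *uniformly Gibbs stable* if $\liminf\gamma_k>1$. It is *uniformly Gibbs polystable* if $\mathbb G$ is reductive, $\liminf\gamma_k\ge1$ and $\liminf\gamma_k^{\mathbb G}>1$.

Fix a maximal compact subgroup $\mathbb K\subset\mathbb G$ and a $\mathbb K$-invariant Fubini–Study metric on $L$, with moment map $\mathbf m$. Dividing $\nu_k$ by Haar measure gives a measure $\nu_k^0$ on $Z_k=\{\sum_i\mathbf m(x_i)=0\}$; see Section 6. If $\mathbb G$ is trivial, then $\nu_k^0=\nu_k$. Our main result is the following.

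**Theorem 1.2.** *For any log Fano pair the following are equivalent:*

1. *it is K-polystable;*
2. *it is uniformly Gibbs polystable;*
3. *it admits a Kähler–Einstein metric.*

*If they hold, then $\nu_k^0$ is finite for large $k$. Under the probability measure $\nu_k^0/\nu^0_k(Z_k)$, the empirical measure converges in probability, exponentially fast in $N$, to the unique normalized Kähler–Einstein volume form $\mu_{KE}$ with $\int\mathbf m\,d\mu_{KE}=0$. If the basis of $V_k$ is orthonormal, then $-\frac1N\log\nu_k^0(Z_k)$ converges to the minimum of the Mabuchi functional.*

The metric is recovered as the Ricci form of $\mu_{KE}$. The equivalence of (1) and (3) is the known theorem quoted above, and we use it. Condition (2) and the convergence are new. They rest on a sharp result about thresholds.

**Theorem 1.3.**

1. *For every polarized klt pair, $\lim_k\gamma_k=\delta(X,\Delta;L)$. In particular, a log Fano pair is K-stable if and only if it is uniformly Gibbs stable.*
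2. *For a log Fano pair with $\mathbb G$ reductive and vanishing Futaki character, $\lim_k\gamma_k^{\mathbb G}$ equals the analytic polystability threshold $\delta^A_{PS}$ of [ABS25], recalled in (2.7).*

We sketch the proof. Put $H_k=-\frac1k\log|D_k|^2$.

**Step 1.** We show that $H_k/N$ is close to the pluricomplex energy of the limiting measure, outside a set of superexponentially small volume. The determinant is a product of $N$ Bergman functions, in any order of the points. For each configuration we find an order in which every factor is well controlled near its own point. Only polynomially many orders are needed.

**Step 2.** Step 1 controls each fixed energy level. A $\bar\partial$-argument on $X^N$, with constants exponential in $N$, extends the control to all levels. This gives the lower bounds in Theorem 1.3.

**Step 3.** A quantization estimate gives the upper bounds.

**Step 4.** The resulting large deviation bounds concentrate $\delta_N$ at the minimizer of the Mabuchi functional.

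The same results show that the non-uniform version of the conjecture [ABS25, Conjecture 1.1] is false.

**Theorem 1.4.** *Let $X$ be the Fermat cubic threefold and $S$ a coordinate hyperplane section. The log Fano pair $(X,\frac23S)$ is Gibbs stable, but it is not K-polystable and has no Kähler–Einstein metric.*

We do not decide whether such an example exists with $\Delta=0$.

The inequality $\limsup\gamma_k\le\delta$ is due to Fujita and Odaka [FO18], following Fujita [Fu16]. The converse is listed as open in [XZ26, Conjecture 15]. Berman proved the convergence of the point processes for positive powers of $|D_k|$ [Be17] and for log Fano curves with trivial $\mathbb G$ [Be21]. In general he reduced it to a conjectural energy bound [Be20].

The polystable statements were conjectured for log Fano manifolds in [ABS25]. That paper proves the equivalence for curves, and the upper bound for a modified threshold on Fano manifolds. Its measure on $Z_k$ is obtained by conditioning, while we use the quotient by Haar measure.

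The paper follows the steps above. Section 2 collects the tools, Sections 3–6 carry out Steps 1–4, and Section 7 proves Theorem 1.4.

## 2. Preliminaries

### 2.1. Energy and entropy

Fix a Fubini–Study metric $h$ on $L$. Its curvature $\omega$ is normalized so that $\frac1k\log|s|^2$ is $\omega$-psh for $0\neq s\in V_k$. Let $\mu_0$ be an adapted probability measure of $(X,\Delta)$, as in [BBEGZ]. In the log Fano case we take the one defined by $h$, after rescaling $h$. The basis defining $D_k$ is orthonormal in $L^2(h^k,\mu_0)$. Then $\nu_k=e^{H_k}\mu_0^N$ in the log Fano case. In general, log canonical thresholds of $\frac1k\operatorname{div}D_k$ are integrability thresholds of $e^{\gamma H_k}\mu_0^N$.

Fix a log resolution $Y\to X$, a Kähler form $\omega_Y\ge\omega$, and a smooth probability volume form $dV$ on $Y$. We identify objects on $X$ with their lifts to $Y$. The density of $\mu_0$ lies in $L^p(dV)$ for some $p>1$, so
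$$\mu_0^N(\Omega)\le C^N\,dV^N(\Omega)^{1-1/p}.\tag{2.1}$$

Write $\operatorname{Ent}(\mu|\nu)$ for relative entropy and $\operatorname{Ent}\mu=\operatorname{Ent}(\mu|\mu_0)$. We often use
$$\int f\,d\mu\le\operatorname{Ent}(\mu|\nu)+\log\int e^f d\nu.\tag{2.2}$$
It implies $\operatorname{Ent}(\mu|dV)\le C(1+\operatorname{Ent}\mu)$.

Let $\mathrm{MA}$ be the Monge–Ampère operator, normalized to have mass one, and let $\mathcal E$ be its primitive with $\mathcal E(0)=0$. For continuous $u$, let $Pu$ be the largest $\omega$-psh function below $u$. The energy of a probability measure of finite entropy is
$$E(\mu)=\sup_{\varphi\in\mathcal E^1}\Big(\mathcal E(\varphi)-\int\varphi\,d\mu\Big)=\sup_{u\in C^0(X)}\Big(\mathcal E(Pu)-\int u\,d\mu\Big).$$
The first supremum is attained at the solution of $\mathrm{MA}(\varphi)=\mu$. Put $F_\gamma=\operatorname{Ent}-\gamma E$, with value $+\infty$ when the entropy is infinite. For a log Fano pair, $F=F_1$ is the Mabuchi functional. The space $\mathcal P(X)$ of probability measures has the weak topology.

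We need three standard facts [BBEGZ, §§1–2].

* **(P1)** There are $\alpha,C>0$ such that $\int e^{-\alpha\psi}dV\le C$ for all $\omega_Y$-psh $\psi$ with $\sup\psi=0$. Hence $\int(-\psi)\,d\mu\le C(1+\operatorname{Ent}(\mu|dV))$.
* **(P2)** The sublevel sets of $\operatorname{Ent}$ and of $\operatorname{Ent}(\cdot|dV)$ are compact, and $E$ is continuous on them.
* **(P3)** For all $q,C>0$, the integral $\int e^{-q\varphi}dV$ is bounded on the set of $\omega$-psh $\varphi$ with $\sup\varphi=0$ and $\mathcal E(\varphi)\ge-C$.

### 2.2. Norms and determinants

For a positive Hermitian form $\mathsf q$ on $V_k$, set $\mathcal L_k(\mathsf q)=-\frac1{kN}\log\det(\mathsf q(s_a,s_b))$. For a subspace $W\ne0$ with $\mathsf q$-orthonormal basis $(e_j)$, set
$$B_W=\sum_j|e_j|^2,\qquad \psi_W=\tfrac1k\log B_W.$$
The function $\psi_W$ is $\omega$-psh and increases with $W$.

Suppose $D_k(x)\neq0$. For $J\subset\{1,\dots,N\}$, let $W_J$ be the space of sections vanishing at all $x_i$ with $i\in J$. It has codimension $|J|$. An orthonormal basis adapted to the flag $W_j=W_{\{1,\dots,j\}}$ makes the evaluation matrix triangular. Therefore
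$$H_k(x)=N\mathcal L_k(\mathsf q)-\sum_{j=1}^N\psi_{W_{j-1}}(x_j).\tag{2.3}$$
The last two terms of the sum add up to $\Psi_{W_{N-2}}(x_{N-1},x_N)$. Here, for a plane $W$ with orthonormal basis $e_1,e_2$,
$$\Psi_W=\tfrac1k\log|e_1\wedge e_2|^2,\qquad (e_1\wedge e_2)(y,y')=e_1(y)e_2(y')-e_2(y)e_1(y').$$

For $u\in C^0(Y)$, put $\mathsf q_u(s)=\int|s|^2e^{-ku}dV$. The measures $dV$ and $\mu_0$ have the Bernstein–Markov property. So $H_k\ge-CN$, and by Berman–Boucksom [BB10],
$$\lim_k\mathcal L_k(\mathsf q_u)=\mathcal E(Pu).\tag{2.4}$$

### 2.3. Group actions

We treat two cases together. Either $\mathbb G$ is the trivial group and $L$ is arbitrary, or the pair is log Fano and $\mathbb G=\operatorname{Aut}^0(X,\Delta)$ is reductive, with $h$ invariant under $\mathbb K$.

Write $|g|=|\xi|$ for $g\in\mathbb K\exp(\sqrt{-1}\xi)$, using an invariant norm on $\operatorname{Lie}\mathbb K$. Define
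$$g^*h=e^{-u_g}h,\qquad \mathcal N_\mu(g)=\int u_g\,d\mu,\qquad \mathcal P_0=\Big\{\mu:\int\mathbf m\,d\mu=0\Big\}.$$
The Kempf–Ness function $\mathcal N_\mu$ is convex along the geodesics of $\mathbb K\backslash\mathbb G$, strictly so if $\operatorname{Ent}\mu<\infty$. It satisfies $|\mathcal N_\mu(g)|\le C|g|$, and $g$ is a critical point exactly when $g_*\mu\in\mathcal P_0$.

By the Kempf–Ness theorem, $x\in X^N$ is semistable if and only if $\mathcal N_{\delta_N}$ is bounded below. Equivalently, its orbit closure meets $Z_k=\{\delta_N\in\mathcal P_0\}$.

We have $g^*\mu_0=e^{-u_g}\mu_0$. Differentiating the total mass gives $\mu_0\in\mathcal P_0$, so $\mathcal N_{\mu_0}$ is proper. If $\operatorname{Ent}\mu<\infty$, then (P1) gives $\mathcal N_\mu\ge\mathcal N_{\mu_0}-C_\mu$. Hence $\mathbb G\mu$ meets $\mathcal P_0$ in exactly one $\mathbb K$-orbit. A change of variables gives
$$\operatorname{Ent}(g_*\mu)=\operatorname{Ent}\mu+\mathcal N_\mu(g),\qquad E(g_*\mu)=E(\mu)+\mathcal N_\mu(g)-\mathcal E(u_g).\tag{2.5}$$
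The map $g\mapsto\mathcal E(u_g)$ is a homomorphism, and it vanishes exactly when the Futaki character does. Define
$$\Gamma_{\mathbb G}=\sup\{\gamma:\ F_\gamma\text{ is bounded below on }\mathcal P_0\}.\tag{2.6}$$

For the trivial group this number, denoted $\Gamma_1$, is the analytic δ-invariant in its entropy form. It equals $\delta(X,\Delta;L)$, by [Zh24] for manifolds and [DZ26] for klt pairs.

If the Futaki character vanishes, (2.5) shows that $F$ is $\mathbb G$-invariant and that $E$ is minimized along each orbit on $\mathcal P_0$. So, as observed in [ABS25],
$$\Gamma_{\mathbb G}=\delta^A_{PS}:=1+\sup\Big\{\epsilon:\ F(\mu)-\epsilon\inf_gE(g_*\mu)\text{ is bounded below}\Big\}.\tag{2.7}$$

## 3. Large deviations of the determinant

### 3.1. Cells

For small $r>0$, take a maximal $r$-separated set $y_1,\dots,y_m$ in $Y$. Partition $Y$ into Borel *cells* with $B(y_a,r/2)\subset Q_a\subset B(y_a,r)$. We write $\operatorname{av}_Q$ for the average with respect to $dV$ or its powers.

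**Lemma 3.1.** *There is $C_0\ge1$ with the following property. For every $M\ge1$ there is $\kappa>0$ such that, for all small $r$, all cells $Q$ and all $\omega$-psh $\psi$,*
$$\sup_Q\psi\ge\sup_Y\psi-\kappa\log\tfrac1r\quad\Longrightarrow\quad\operatorname{av}_Qe^{-M\psi}\le C_0e^{-M\sup_Q\psi}.$$
*The same holds for products of two cells in $Y\times Y$.*

*Proof.* Normalize $\sup\psi=0$. For a uniform constant $c>1$, there are coordinates on the closed unit ball such that $\{|z|\le r/c\}\subset Q\subset\{|z|<cr\}$ and $v=\psi+c|z|^2$ is psh.

The function $\sigma(t)=\sup_{|z|\le e^t}v$ is convex and increasing, with $\sigma(0)\le c$ and $\sigma(\log cr)\ge-\kappa\log\frac1r$. For small $r$, its slope to the left of $\log 5cr$ is therefore at most $2\kappa$. Thus
$$v\le\sup_Q\psi+r^2+2\kappa\log(5c^2)\quad\text{on }\{|z|\le5cr\}.$$
Choose $\kappa$ and $r$ so that the last two terms add up to less than $1/(2M)$. Choose $y\in Q$ with $\psi(y)>\sup_Q\psi-1/(2M)$. Then $M(v-v(y))<1$ on the ball of radius $4cr$ about $y$.

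By [Hö90, Proposition 4.4.5], the average of $e^{-M(v-v(y))}$ over the ball of radius $2cr$ about $y$ is bounded by a dimensional constant. This ball contains $Q$ and has comparable volume. The proof on $Y\times Y$ is identical. ∎

### 3.2. The main estimate

A *box* is a product $\mathbf Q=\prod_{i=1}^NQ_{a(i)}$. We say that the index $i$ lies in the cell $Q_{a(i)}$. Let $N_a$ be the number of indices in $Q_a$, and put
$$p_a=N_a/N,\qquad \mu_p=\sum_ap_a\frac{dV|_{Q_a}}{dV(Q_a)}.$$

**Proposition 3.2.** *Fix $\Lambda,M\ge1$. If $r$ is small enough, then for all large $k$, every box with $\operatorname{Ent}(\mu_p|dV)\le\Lambda$ satisfies*
$$\operatorname{av}_{\mathbf Q}e^{MH_k}\le(3C_0)^Ne^{MNE(\mu_p)}.$$

*Proof.* Put $T=\kappa\log\frac1r$, with $\kappa$ from Lemma 3.1. All smallness conditions on $r$ below depend only on $\Lambda$ and $M$. It suffices to prove the inequality along a subsequence of any given sequence of boxes with $k\to\infty$. We only consider cells with $N_a>0$.

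*Step 1: a norm adapted to the box.* For $t=(t_a)$, set
$$\mathsf q^t(s)=\sum_ae^{-kt_a}\operatorname{av}_{Q_a}|s|^2,\qquad\Theta(t)=\mathcal L_k(\mathsf q^t)-\sum_ap_at_a.$$
The function $\Theta$ is unchanged by adding a constant to all $t_a$. Each cell alone defines a norm, so $\Theta(t)\le C_k+\min_at_a-\sum_a p_at_a$. Hence $\Theta$ has a maximum point $t$. From now on, $B_W$ and $\psi_W$ refer to $\mathsf q^t$. The critical point equations are
$$e^{-kt_a}\operatorname{av}_{Q_a}B_{V_k}=N_a.\tag{3.1}$$
Normalize $t$ so that $\varphi_k=\psi_{V_k}$ has supremum $0$. Jensen's inequality gives
$$\operatorname{av}_{Q_a}\varphi_k-\tfrac1k\log N\le t_a\le0.\tag{3.2}$$

Pass to a subsequence along which $\varphi_k\to\varphi$ in $L^1$ and $p\to p^\infty$. If $u>\varphi$ is continuous, Hartogs' lemma gives $\varphi_k\le u$ for large $k$, and then $\mathsf q_u\le\mathsf q^t$. Applying (2.4) and letting $u$ decrease to $\varphi$, we get $\limsup\mathcal L_k(\mathsf q^t)\le\mathcal E(\varphi)$.

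Also $\Theta(t)\ge\Theta(0)\ge-o(1)$, because the form with all $t_a=0$ is at most $C_r\mathsf q_0$. Together with (3.2), this gives
$$0\le\limsup\Theta(t)\le\mathcal E(\varphi)-\int\varphi\,d\mu_{p^\infty}\le E(\mu_{p^\infty})=\lim E(\mu_p).\tag{3.3}$$
The last equality is (P2).

By (3.3) and (P1), $\mathcal E(\varphi)\ge-C(1+\Lambda)$. Then (P3) and Jensen's inequality give
$$\operatorname{av}_{Q_a}\varphi\ge-\tfrac1q\log(C_{q,\Lambda}r^{-2n})$$
for every $q>0$. Take $q=8n/\kappa$ and $r$ small. By (3.2), for large $k$,
$$-T/2\le t_a\le0.\tag{3.4}$$

*Step 2: estimates for subspaces.* Put $b_a(W)=e^{-kt_a}\operatorname{av}_{Q_a}B_W$. Then
$$0\le b_a(W)\le N_a,\qquad\sum_ab_a(W)=\dim W.\tag{3.5}$$
Call $Q_a$ *good for $W$* if $b_a(W)\ge1/m$. In that case $\sup_{Q_a}\psi_W\ge t_a-\frac1k\log m\ge-T$. Since $\psi_W\le0$, Lemma 3.1 gives, for large $k$,
$$\operatorname{av}_{Q_a}e^{-M\psi_W}\le2C_0e^{-Mt_a}.\tag{3.6}$$
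Every $W\ne0$ has a good cell, so $\sup\psi_W\ge-T$. Below, $C_1\ge1$ denotes constants that may depend on $r$ and $M$, but not on $k$.

(a) *There is $\eta=\eta(M)\in(0,\frac14)$ such that $\operatorname{codim}W\le\eta N$ implies $\int_Ye^{-M\psi_W}dV\le C_1$.*

Choose sections $\sigma_j$ that generate a multiple $lL$, with $|\sigma_j|\le1$ and $\max_j|\sigma_j|\ge c>0$. Put $\lambda=\min(\frac{\alpha}{2M},\frac14)$, and write $k=le+b$ with $\lambda k\le b\le2\lambda k$. If $\eta<\lambda^n/2$, then $h^0(bL)>\eta N$ for large $k$. So for each $j$, the space $W$ contains a section $\sigma_j^e\tau_j$, where $\tau_j\in H^0(bL)$ and $\sup|\tau_j|=1$.

By (3.4), $\mathsf q^t(\sigma_j^e\tau_j)\le me^{kT/2}$. Thus $\psi_W\ge\frac1k\log|\tau_j|^2-C_1$ on the set where $|\sigma_j|\ge c$. These sets cover $Y$, and $Mb/k\le\alpha$. Now (P1) proves (a).

(b) *For small $r$ and every $\omega$-psh $\psi$, all but at most $\eta N$ indices $i$ satisfy $\sup_{Q_{a(i)}}\psi\ge\sup\psi-T/3$.*

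Indeed, (P1) applied to $\mu_p$ bounds the proportion of exceptions by $3C(1+\Lambda)/T$.

Fix $x\in\mathbf Q$ with $D_k(x)\ne0$. If $J$ is a nonempty proper set of indices, then some $i\in J$ satisfies
$$\operatorname{av}_{Q_{a(i)}}e^{-M\psi_{W_J}}\le C_1.\tag{3.7}$$
This follows from (a) if $|J|\le\eta N$, and from (b) and Lemma 3.1 otherwise.

*Step 3: the last one or two points.* We claim that one of the following holds:
$$\operatorname{av}_{Q_{a(i)}}e^{-M\psi_{W_{\{i\}^c}}}\le C_1\ \text{ for some }i,\qquad\text{or}\qquad\operatorname{av}_{Q_{a(i)}\times Q_{a(j)}}e^{-M\Psi_{W_{\{i,j\}^c}}}\le C_1\ \text{ for some }i\ne j.\tag{3.8}$$

Let $\ell_i$ span the line $W_{\{i\}^c}$, with $\sup|\ell_i|=1$. By (b), and since $\eta<\frac14$, there are $i\ne j$ with
$$\sup_{Q_{a(j)}}|\ell_i|\ge e^{-kT/6},\qquad\sup_{Q_{a(i)}}|\ell_j|\ge e^{-kT/6}.$$
If $\sup_{Q_{a(i)}}|\ell_i|\ge e^{-kT/2}$, then Lemma 3.1 gives the first alternative. Otherwise, for large $k$,
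$$\sup_{Q_{a(i)}\times Q_{a(j)}}|\ell_i\wedge\ell_j|\ge e^{-kT/3}-e^{-kT/2}\ge\tfrac12e^{-kT/3},$$
while $|\ell_i\wedge\ell_j|\le2$ everywhere.

The sections $\ell_i,\ell_j$ span $W=W_{\{i,j\}^c}$. So $\Psi_W$ differs from $\frac1k\log|\ell_i\wedge\ell_j|^2$ by a constant, and it satisfies the hypothesis of Lemma 3.1 on this product of cells. Moreover, $e_1\wedge e_2$ has squared norm $2$ for $\mathsf q^t\otimes\mathsf q^t$, so (3.4) gives $\sup\Psi_W\ge-T-o(1)$. The second alternative follows.

*Step 4: ordering the points.* Start with all indices and delete the one or two given by (3.8). Let $J$ denote the current set of remaining indices. Repeat the following until $J$ is empty.

* **(R)** If a cell that is good for $W_J$ contains indices of $J$, delete all of them, in decreasing order.
* **(X)** Otherwise, delete one index satisfying (3.7).

Each step (R) empties a cell. Suppose a step (X) does not empty a cell, and let $\mathcal A$ be the set of cells emptied so far. After this step,
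$$\dim W_J=N-|J|\ge1+\sum_{a\in\mathcal A}N_a.$$
By (3.5), some cell outside $\mathcal A$ is good for $W_J$, so the next step is of type (R).

There are thus at most $m$ steps of each type. Each step is specified by a cell or an index. So the number of possible records of the procedure is bounded by a polynomial in $N$, whose degree depends only on $m$.

Fix a record, and renumber the points in the reverse order of deletion. The space $W_{j-1}$ contains the space $W_J$ that was used when the $j$-th point was deleted. By monotonicity, (3.6) or (3.7) holds for $\psi_{W_{j-1}}$ on the cell of the $j$-th point.

This inequality is a condition on $x_1,\dots,x_{j-1}$ alone. Likewise, (3.8) is a condition on the points preceding the last one or two. We can therefore use (2.3) and integrate over the set defined by these conditions, starting from the last variable. Summing over all records, and using $2C_0e^{-Mt_a}\ge1$, we obtain
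$$\operatorname{av}_{\mathbf Q}e^{MH_k}\le N^{O(1)}C_1^{m+1}e^{MN\mathcal L_k(\mathsf q^t)}\prod_i2C_0e^{-Mt_{a(i)}}=e^{o(N)}(2C_0)^Ne^{MN\Theta(t)}.$$
Now apply (3.3). ∎

### 3.3. The large deviation principle

**Theorem 3.3.** *Let $\operatorname{Ent}\mu<\infty$ and $\epsilon,\Lambda>0$. There is a neighborhood $\mathcal U$ of $\mu$ such that, for large $k$,*
$$\mu_0^N\big(\delta_N\in\mathcal U,\ |H_k/N-E(\mu)|>\epsilon\big)\le e^{-\Lambda N}.$$

*Proof.* By (2.1) it suffices to prove this for $dV^N$. We may assume $\Lambda\ge\operatorname{Ent}(\mu|dV)$.

For the lower deviation, choose a continuous $u$ with $\mathcal E(Pu)-\int u\,d\mu>E(\mu)-\epsilon/4$. We have
$$\int e^{-kH_k-k\sum_i u(x_i)}dV^N=N!\,e^{-kN\mathcal L_k(\mathsf q_u)}.$$
For small $\mathcal U$, Markov's inequality and (2.4) bound the volume in question by $N!\,e^{-\epsilon kN/4}$. This is superexponentially small.

For the upper deviation, choose $M$ with $M\epsilon/2>\Lambda+1+\log3C_0$. The boxes with a given vector $p$ have total volume at most $e^{-N\operatorname{Ent}(\mu_p|dV)}$, and there are at most $(N+1)^m$ such vectors. So we may discard the boxes with $\operatorname{Ent}(\mu_p|dV)>\Lambda+1$.

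On a box, $\delta_N$ is within Wasserstein distance $2r$ of $\mu_p$. If $\mathcal U$ and $r$ are small, (P2) therefore gives $E(\mu_p)<E(\mu)+\epsilon/2$ for every remaining box that meets $\{\delta_N\in\mathcal U\}$. Proposition 3.2 and Markov's inequality finish the proof. ∎

**Corollary 3.4.** *Under $\mu_0^N$, the pair $(\delta_N,H_k/N)$ satisfies the large deviation principle with speed $N$. Its rate function at $(\mu,e)$ is $\operatorname{Ent}\mu$ if this is finite and $e=E(\mu)$, and is $+\infty$ otherwise.*

*Proof.* Sanov's theorem and Theorem 3.3 give these rates on small neighborhoods of each point. Exponential tightness follows by covering each compact set $\{\operatorname{Ent}\le\Lambda\}$ with finitely many neighborhoods from Theorem 3.3. ∎

## 4. Uniform integrability

Corollary 3.4 gives no information at levels $H_k/N\to\infty$, which are the ones that determine $\gamma_k$. We reach them by a cut-off argument of the kind used for the openness conjecture; compare [GZ15].

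Cover $X$ by finitely many small open sets $U'\Subset U$. We take $U$ Stein, and such that multiples of $L$ and $K_X+\Delta$ are trivial near $\overline U$. For products $\Omega'=\prod_iU'_i\Subset\Omega=\prod_iU_i$ of $N$ such sets, we have the following.

**Lemma 4.1.** *Let $0<\gamma<\gamma'$ and $C_1>0$. There are $R,C>0$, independent of $k$ and $\Omega$, such that*
$$\mu_0^N(\Omega\cap\{H_k\ge RN\})\le e^{(C_1-\gamma'R)N}\quad\Longrightarrow\quad\int_{\Omega'}e^{\gamma H_k}d\mu_0^N\le e^{CN}.$$

*Proof.* Let $U^\circ$ be the complement in $U$ of a principal divisor containing $X_{\rm sing}\cup\operatorname{Supp}\Delta$. It is a Stein manifold. A generator of a multiple of $K_X+\Delta$ defines a Ricci-flat volume form on $U^\circ$, comparable to $\mu_0$. Let $\lambda$ be the product of these forms.

Since $X$ is normal and $\Delta$ is effective, $L^2$ holomorphic functions on $U^\circ$ extend to $U$. The closed graph theorem bounds their supremum on $U'$ by their $L^2$ norm. Applying this in each variable gives
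$$\sup_{\Omega'}|f|^2\le C_2^N\int_\Omega|f|^2d\lambda\qquad(f\in\mathcal O(\Omega)).\tag{4.1}$$

Adding local potentials of $\omega$ and a constant to $-H_k$, we obtain a psh function $v<0$ on $\Omega$ with $|v+H_k|\le C_3N$. Put $\tau=(R+C_3)N$. The hypothesis gives
$$\lambda(v<-\tau)\le e^{C_4N-\gamma'\tau},$$
where $C_4$ is independent of $R$.

We work on the Stein manifold $\prod U_i^\circ\setminus\{D_k=0\}$, where $v$ is smooth. Let $0\le\chi\le1$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Put $\eta=(\gamma'-\gamma)/2$ and
$$\Phi=\gamma v+\eta\log(1+e^{v+\tau}).$$
This function is psh. On $\{-1\le v+\tau\le0\}$ it satisfies $\sqrt{-1}\partial\bar\partial\Phi\ge c\sqrt{-1}\partial v\wedge\bar\partial v$.

Since $\lambda$ is Ricci-flat, the Hörmander–Demailly estimate [De82] applies to functions. It gives $w$ with $\bar\partial w=\bar\partial\chi(v+\tau)$ and
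$$\int|w|^2e^{-\Phi}d\lambda\le Ce^{\gamma\tau}\lambda(v<-\tau).$$
As $\Phi\le\gamma v+\eta(\tau+1)$, it follows that
$$\int|w|^2e^{-\gamma v}d\lambda\le Ce^{C_4N-\eta\tau}.$$

The function $f=\chi(v+\tau)-w$ is holomorphic and square integrable, so it extends to $\Omega$. It satisfies $\int|f-1|^2d\lambda\le Ce^{C_4N-\eta\tau}$. For large $R$, (4.1) gives $|f|\ge\frac12$ on $\Omega'$. Hence
$$\int_{\Omega'}e^{-\gamma v}d\lambda\le4\int|f|^2e^{-\gamma v}d\lambda\le8e^{\gamma(\tau+1)}\lambda(\Omega)+8\int|w|^2e^{-\gamma v}d\lambda\le e^{CN}.\qquad∎$$

**Proposition 4.2.** *Let $\mathcal C\subset\mathcal P(X)$ be closed, and suppose $F_{\gamma'}$ is bounded below on a neighborhood of $\mathcal C$. Let $0<\gamma<\gamma'$. For large $k$, the function $e^{\gamma H_k}$ is $\mu_0^N$-integrable near every configuration with $\delta_N\in\mathcal C$. Moreover,*
$$\limsup_k\frac1N\log\int_{\{\delta_N\in\mathcal C\}}e^{\gamma H_k}d\mu_0^N\le-\inf_{\mathcal C}F_\gamma.\tag{4.2}$$
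*For every open $\mathcal U\subset\mathcal P(X)$, with no further assumption,*
$$\liminf_k\frac1N\log\int_{\{\delta_N\in\mathcal U\}}e^{\gamma H_k}d\mu_0^N\ge-\inf_{\mathcal U}F_\gamma.\tag{4.3}$$

*Proof.* Choose a closed neighborhood $\mathcal C'$ of $\mathcal C$ on which $F_{\gamma'}\ge1-C_1$. For each fixed $R$ and all large $k$, Corollary 3.4 gives
$$\mu_0^N(\delta_N\in\mathcal C',\,H_k\ge RN)\le e^{(C_1-\gamma'R)N}.$$
Take the sets $U$ so small that every $\Omega$ meeting $\{\delta_N\in\mathcal C\}$ lies in $\{\delta_N\in\mathcal C'\}$. There are at most $C^N$ products $\Omega$. Lemma 4.1 therefore bounds the integral of $e^{\gamma H_k}$ over a neighborhood of $\{\delta_N\in\mathcal C\}$ by $e^{CN}$.

The same bound for an exponent in $(\gamma,\gamma')$ is the moment condition in Varadhan's lemma [DeZ98, §4.3]. That lemma and Corollary 3.4 give (4.2) and (4.3). ∎

**Remark 4.3.** Suppose that on $o(N)$ of the factors we replace $\mu_0$ by an adapted probability measure for another klt boundary. Proposition 4.2 still holds, with the same $F_\gamma$. Indeed, (2.1) still holds, Sanov's theorem has the same rate function, and the proof of Lemma 4.1 allows each factor its own boundary.

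## 5. Convergence of the thresholds

By Section 2.3, Theorem 1.3 is a consequence of the following statement. Its last assertion also uses the equivalence of K-stability with $\delta>1$ from [LXZ22].

**Theorem 5.1.** *In both cases of Section 2.3, $\lim_k\gamma_k^{\mathbb G}=\Gamma_{\mathbb G}$.*

We need two lemmas. The first uses an auxiliary Monge–Ampère equation, in the spirit of [GPT23].

**Lemma 5.2.** *For each $\epsilon>0$ there is $K>0$ such that every $\mu$ of finite entropy admits an $\omega$-psh function $u$ with*
$$-K(1+\operatorname{Ent}\mu)\le u\le0,\qquad\mathcal E(u)-\int u\,d\mu\ge E(\mu)-\epsilon(1+\operatorname{Ent}\mu).$$

*Proof.* Solve $\mathrm{MA}(\varphi)=\mu$ with $\sup\varphi=0$. Put $T=K(1+\operatorname{Ent}\mu)$ and $u=\max(\varphi,-T)$. Since $\mathcal E(u)\ge\mathcal E(\varphi)$, it suffices to bound $\int(u-\varphi)\,d\mu$.

By (P1), $s=\mu(\varphi<-T)\le C/K$. We may assume $0<s<\frac12$. Solve $\mathrm{MA}(v)=s^{-1}1_{\{\varphi<-T\}}\mu$ with $\sup v=0$, and put $w=(2s)^{1/n}v-T$.

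The function $w$ is $\omega$-psh, and $\mathrm{MA}(w)\ge2\mu$ on $\{\varphi<w\}\subset\{\varphi<-T\}$. The comparison principle forces $\mu(\varphi<w)=0$. Therefore
$$\int(u-\varphi)\,d\mu\le(2s)^{1/n}\int(-v)\,d\mu\le CK^{-1/n}(1+\operatorname{Ent}\mu).\qquad∎$$

The second lemma combines the quantization argument of [Zh24] with a perturbation of the class as in [LTW17].

**Lemma 5.3.** *Let $\epsilon>0$. For all large $k$, if probability measures $\mu_1,\dots,\mu_N$ have a mean $\mu$ of finite entropy, then*
$$\frac1N\int H_k\,d\mu_1\cdots d\mu_N\ge E(\mu)-\epsilon(1+\operatorname{Ent}\mu).$$

*Proof.* Fix an ample line bundle $L'$ on $Y$, with a metric of curvature $\omega'>0$. Let $l$ be large with $lL$ Cartier, and put
$$e=\lceil k/l\rceil,\qquad\omega_l=\omega+\omega'/l,\qquad\tilde V=H^0(Y,K_Y+e(lL+L')).$$
The constants $C$ below are independent of $l$, and $k$ is large in terms of $l$.

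Take $u$ from Lemma 5.2. On $\tilde V$, set $\tilde{\mathsf q}_u(s)=\int|s|^2e^{-elu}dV$, where $K_Y$ has the metric induced by $dV$. Put $\Xi(u)=\log\det(\tilde{\mathsf q}_u/\tilde{\mathsf q}_0)$.

Let $u_t\le0$ be the bounded $\omega_l$-psh geodesic from $0$ to $u$. By Berndtsson's theorem [Bn09], $\Xi(u_t)$ is concave. Hence
$$\Xi(u)\le el\int(-\dot u_0)\,d\beta,$$
where $\beta$ is the Bergman measure of $\tilde{\mathsf q}_0$. Bergman kernel asymptotics give $\beta\le(1+C/l)N\,\mathrm{MA}_{\omega_l}(0)$.

The energy $\mathcal E_{\omega_l}$ is affine along the geodesic and satisfies $\mathcal E_{\omega_l}(u_t)\le\int u_t\,\mathrm{MA}_{\omega_l}(0)$. So $\int\dot u_0\,\mathrm{MA}_{\omega_l}(0)\ge\mathcal E_{\omega_l}(u)$. Expanding the mixed Monge–Ampère terms gives $|\mathcal E_{\omega_l}(u)-\mathcal E(u)|\le C\|u\|_\infty/l$. Altogether,
$$\Xi(u)/(kN)\le-\mathcal E(u)+C\|u\|_\infty/l.$$

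Choose a section $\sigma$ of $K_Y+(el-k)L+eL'$ with $\sup|\sigma|=1$. Define $\mathsf q(s)=\tilde{\mathsf q}_u(\sigma s)$ on $V_k$. Since $\tilde{\mathsf q}_u\ge\tilde{\mathsf q}_0$, interlacing of eigenvalues bounds their relative determinant on $\sigma V_k$ by $e^{\Xi(u)}$. Also $\tilde{\mathsf q}_0(\sigma s)\le\mathsf q_0(s)$. Therefore
$$\mathcal L_k(\mathsf q)\ge\mathcal E(u)-C\|u\|_\infty/l-o(1).$$

The function $\psi=\psi_{V_k}$ of $\mathsf q$ satisfies $\int e^{k(\psi-u)}|\sigma|^2dV\le N$. Moreover, $\frac1k\log|\sigma|^2$ is $(C/l)\omega_Y$-psh. So (2.2) and (P1) give
$$\int(\psi-u)\,d\mu\le\frac Cl(1+\operatorname{Ent}\mu).$$
Finally, (2.3) gives $H_k\ge N\mathcal L_k(\mathsf q)-\sum_i\psi(x_i)$. Integrate this inequality, and choose $l$ large in terms of $K$ and $\epsilon$. ∎

*Proof of Theorem 5.1.* Suppose $\nu\le2\mu_0$ is a probability measure and $\tilde\mu=(1-s)\mu+s\nu$. Convexity of the entropy, and testing $E(\tilde\mu)$ against the potential of $\mu$, give
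$$\operatorname{Ent}\tilde\mu\le\operatorname{Ent}\mu+1,\qquad E(\tilde\mu)\ge E(\mu)-Cs(1+\operatorname{Ent}\mu).\tag{5.1}$$

*Lower bound.* Let $0<\gamma<\Gamma_{\mathbb G}$ and $s>0$. The covariance of $\mathbf m$ under $\mu_0$ is nondegenerate. So the moments of the measures $\nu=(1+\langle\mathbf m,\xi\rangle)\mu_0$, with $\xi$ small, fill a neighborhood of $0$.

For every $\mu$ close enough to $\mathcal P_0$, we can thus arrange $\tilde\mu\in\mathcal P_0$. By (5.1), $F_{\gamma/(1+C\gamma s)}$ is bounded below on a neighborhood of $\mathcal P_0$.

Proposition 4.2 now shows that the threshold at every point of $Z_k$ is at least $\gamma/(1+C\gamma s)-s$ for large $k$. The local threshold is lower semicontinuous and $\mathbb G$-invariant. So the same bound holds on the whole semistable locus. Let $s\to0$ and $\gamma\to\Gamma_{\mathbb G}$.

*Upper bound.* Let $0<\gamma<\limsup\gamma_k^{\mathbb G}$ and $s>0$. Put $c_0=\min_{|g|=1}\mathcal N_{\mu_0}(g)>0$ and
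$$\mathcal S=\{\nu:\ \mathcal N_\nu(g)\ge sc_0/2\text{ whenever }|g|=1\}.$$
For the trivial group, take $\mathcal S=\mathcal P(X)$. By convexity of $\mathcal N_{\delta_N}$, the set $\{\delta_N\in\mathcal S\}$ is a compact subset of the semistable locus.

Partition $X$ into $m$ Borel sets, on each of which every $u_g$ with $|g|=1$ oscillates by at most $sc_0/4$. Fix a large $k$ with $\gamma_k^{\mathbb G}>\gamma$. Then $e^{\gamma H_k}$ has finite integral over $\{\delta_N\in\mathcal S\}$.

Given $\mu\in\mathcal P_0$ of finite entropy, put $\tilde\mu=(1-s)\mu+s\mu_0$. Then $\mathcal N_{\tilde\mu}\ge sc_0$ on $\{|g|=1\}$. Write $\tilde\mu=\frac1N\sum_i\mu_i$, where all but at most $m$ of the probability measures $\mu_i$ are normalized restrictions of $\tilde\mu$ to a set of the partition.

Since $N$ is large, $\bigotimes_i\mu_i$ is carried by $\{\delta_N\in\mathcal S\}$. Since $\mu_i\le N\tilde\mu$, its entropy is at most $N(\operatorname{Ent}\tilde\mu+\log N)$. By (2.2),
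$$\frac\gamma N\int H_k\,d\mu_1\cdots d\mu_N\le\operatorname{Ent}\tilde\mu+C_k,$$
where $C_k$ is independent of $\mu$.

Lemma 5.3 with $\epsilon=s$, together with (5.1), gives $\gamma E(\mu)\le(1+C\gamma s)\operatorname{Ent}\mu+C_k'$. Letting $s\to0$, we conclude that $\Gamma_{\mathbb G}\ge\gamma$. ∎

## 6. Construction of the Kähler–Einstein metric

We now prove Theorem 1.2. Besides the equivalence of (1) and (3), we use the following known facts.

* The Kähler–Einstein measures are the minimizers of $F$. If they exist, they form one $\mathbb G$-orbit, the group $\mathbb G$ is reductive, and their stabilizers are maximal compact subgroups [BBEGZ, §§4–5].
* If a Kähler–Einstein metric exists, then $F(\mu)\ge\epsilon\inf_gE(g_*\mu)-C$ for some $\epsilon>0$ [Da17].

**Equivalence of (2) and (3).** If (3) holds, then $F$ is bounded below. So $\Gamma_1\ge1$, and the Futaki character vanishes by (2.5). The second fact and (2.7) give $\Gamma_{\mathbb G}>1$. Theorem 5.1 then gives (2).

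Conversely, (2) and Theorem 5.1 give $\Gamma_1\ge1$ and $\Gamma_{\mathbb G}>1$. By (2.5), for each $0<\gamma<1$ the function $(1-\gamma)\mathcal N_{\mu_0}(g)+\gamma\mathcal E(u_g)$ is bounded below. As $|\mathcal N_{\mu_0}(g)|\le C|g|$, the homomorphism $\mathcal E(u_g)$ must vanish. So $F$ is $\mathbb G$-invariant.

Since $\Gamma_{\mathbb G}>1$, we have $F\ge c\operatorname{Ent}-C$ on $\mathcal P_0$ for some $c>0$. By (P2), $F|_{\mathcal P_0}$ has compact sublevel sets and attains its minimum. Every orbit of finite entropy meets $\mathcal P_0$, so this is a global minimum. This proves (3).

**Uniqueness in $\mathcal P_0$.** The minimizers in $\mathcal P_0$ form one $\mathbb K$-orbit. If $\mu$ is one of them and $g_*\mu=\mu$, then $g$ is a critical point of $\mathcal N_\mu$, so $g\in\mathbb K$. The stabilizer of $\mu$ is maximal compact, so it equals $\mathbb K$. The orbit is therefore a single point $\mu_{KE}$.

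**The reduced measure.** Put $\mathsf B=\{\exp(\sqrt{-1}\xi):|\xi|\le1\}$. For large $k$, the configurations with infinite stabilizer form a null set. Away from them, the action map $\mathsf B\times Z_k\to X^N$ is injective. Define
$$\nu_k^0(\Sigma)=\nu_k(\mathsf B\cdot\Sigma),\qquad\Sigma\subset Z_k.$$
The group $\mathbb G$ multiplies $\nu_k$ by a positive character. So, up to a constant factor, $\nu_k^0$ is the quotient of $\nu_k$ by Haar measure and does not depend on the radius of $\mathsf B$.

**Convergence.** Assume (1)–(3). By the proof of Theorem 5.1, $F_{\gamma'}$ is bounded below near $\mathcal P_0$ for some $\gamma'>1$. By (2.5), the same holds near the compact set $\mathsf B\mathcal P_0$. For closed $\mathcal C\subset\mathcal P_0$, the bound (4.2) and the invariance of $F$ give
$$\limsup_k\frac1N\log\nu_k^0(\delta_N\in\mathcal C)\le-\inf_{\mathsf B\mathcal C}F=-\inf_{\mathcal C}F.\tag{6.1}$$

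The open set $\mathcal U=\{\nu:\mathcal N_\nu>0\text{ on }|g|=1\}$ contains $\mu_{KE}$. If $\delta_N(x)\in\mathcal U$, then $\mathcal N_{\delta_N}$ attains its minimum at some $g$ with $|g|<1$, so $x\in\mathsf B\cdot Z_k$. Hence (4.3) gives
$$\liminf_k\frac1N\log\nu_k^0(Z_k)\ge-F(\mu_{KE}).$$
Together with (6.1) for $\mathcal C=\mathcal P_0$, this proves finiteness and the limit of the total masses.

If $\mathcal C$ does not contain $\mu_{KE}$, compactness of the sublevel sets gives $\inf_{\mathcal C}F>F(\mu_{KE})$. So the event $\{\delta_N\in\mathcal C\}$ has probability at most $e^{-cN}$ for some $c>0$ and all large $k$. This proves Theorem 1.2. ∎

## 7. A Gibbs stable pair without a Kähler–Einstein metric

We prove Theorem 1.4. Write $z'=(z_1,\dots,z_4)$ and $f=z_1^3+\dots+z_4^3$, and consider the family
$$X_t=\{t^3z_0^3+f(z')=0\}\subset\mathbb P^4,\qquad\Delta_t=\tfrac23\{z_0=0\}.$$
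Thus $(X,\frac23S)=(X_1,\Delta_1)$. We have $kL=\mathcal O(d)$ with $d=4k/3$.

Since $h^0(X,\mathcal O(j))=\frac12\big((j+1)^3+j+1\big)$, the normalized total vanishing order of $V_k$ along $S$ is
$$S_k=\frac1{kN}\sum_{j=0}^{d-1}h^0(X,\mathcal O(j))=\frac13\cdot\frac{d^2+d+2}{d^2+2d+2}<\frac13.\tag{7.1}$$
The limit $\frac13$ is the log discrepancy of $S$, so $\delta\le1$. As $\operatorname{Aut}(X)$ is finite, the pair is not K-polystable and has no Kähler–Einstein metric.

Let $\mathcal B_t=(\Delta_t)_N+\frac1k\operatorname{div}D_k$ be the corresponding boundary on $X_t^N$. We must show that $(X^N,\mathcal B_1)$ is klt for large $k$.

**Step 1: the central fiber.** We claim the following. For each $\theta\in(0,\frac13)$ and all large $k$, the pair $(X_0^N,\mathcal B_0)$ is klt at every configuration with at least $\theta N$ points off $S$ and at least $\theta N$ points off the vertex.

The Fermat cubic surface $S$ is Kähler–Einstein [Ti00]. By the Calabi ansatz, so is the projective cone $(X_0,\frac23S)$; see [LL19, §3]. Its group $\mathbb G=\mathbb C^*$ translates the function $\rho=\log(|z_0|/|z'|)$. After applying an element of $\mathbb G$, such a configuration has $\delta_N$ in the closed set
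$$\mathcal C=\{\mu:\ \mu(\rho\le0)\ge\theta,\ \mu(\rho\ge0)\ge\theta\}.$$

Let $\mu$ have finite entropy and lie in the neighborhood of $\mathcal C$ given by $\mu(\rho<1)>\theta/2$ and $\mu(\rho>-1)>\theta/2$. Write $\mu=g_*\nu$ with $\nu\in\mathcal P_0$. Then $\nu$ gives mass at least $\theta/2$ to $\{|\rho|\ge c|g|-1\}$, for a fixed $c>0$.

By (P1), $\int|\rho|\,d\nu\le C(1+\operatorname{Ent}\nu)$. So $|g|\le C_\theta(1+\operatorname{Ent}\nu)$. Using (2.5), the inequality $\Gamma_{\mathbb G}>1$, and $F(\nu)=F(\mu)$, we get
$$\operatorname{Ent}\mu\le C'_\theta(1+\operatorname{Ent}\nu)\le C''_\theta\,(F(\mu)+C).$$
Thus $F_{\gamma'}$ is bounded below near $\mathcal C$ for some $\gamma'>1$. Proposition 4.2 proves the claim.

**Step 2: few points on $S$.** Put $S^{(i)}=\mathrm{pr}_i^*S$. We claim that if $|I_k|=o(N)$, then
$$\Big(X^N,\ \tfrac23\sum_{i\in I_k}S^{(i)}+\tfrac1k\operatorname{div}D_k\Big)$$
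is klt for large $k$.

The Fermat cubic threefold is Kähler–Einstein [Ti00], and $-K_X=\frac32L$. Hence $F_{3/2}$ is bounded below for the polarized pair $(X,0;L)$. The claim follows from Remark 4.3.

**Step 3: conclusion.** Suppose that, for infinitely many $k$, there is a divisorial valuation $w$ over $X^N$ whose log discrepancy satisfies $A_{\mathcal B_1}(w)\le0$. Put $b_i=w(S^{(i)})$. By Step 2, there is a fixed $\theta\in(0,\frac13)$ such that at least $\theta N$ of the $b_i$ are positive when $k$ is large. Let $\xi>0$ be the $\lceil\theta N\rceil$-th largest $b_i$.

Let $\mathcal Z\to\mathbb A^1$ be the family with fibers $X_t^N$, and let $\mathcal B$ be the relative boundary. Over $t\ne0$, the substitution $z_0\mapsto tz_0$ identifies $\mathcal Z$ with $X^N\times\mathbb C^*$. Extend $w$ by
$$\tilde w\Big(\sum_j a_jt^j\Big)=\min_j\big(w(a_j)+j\xi\big).$$
The log discrepancy of $\tilde w$ for the pair $(X^N\times\mathbb A^1,\mathcal B_1\times\mathbb A^1+X^N\times\{0\})$ is $A_{\mathcal B_1}(w)$.

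The center of $\tilde w$ on $\mathcal Z$ lies in $X_0^N$. At its generic point, the $i$-th coordinate is off the vertex if $b_i\ge\xi$, and off $S$ if $b_i\le\xi$. Step 1 and inversion of adjunction [KM98, Theorem 5.50] give
$$A_{\mathcal Z,\mathcal B+X_0^N}(\tilde w)\ge0.$$

We compare the two log discrepancies. Let $\varpi_t$ be the Poincaré residue form of $X_t$. Use the basis of sections $z_0^jp(z')$, where $p$ runs over a basis of $(\mathbb C[z']/f)_{d-j}$. It is a basis on every fiber, including $X_0$. The boundary $\mathcal B+X_0^N$ is the polar divisor of the multivalued form
$$\prod_{i=1}^N\frac{\varpi_t(x_i)}{z_0(x_i)^{2/3}}\cdot D_k^{-1/k}\wedge\frac{dt}t.$$
The product pair is defined by the same expression formed on $X_1$.

Under our identification, $\varpi_t=t^{-1}\varpi_1$, the coordinate $z_0$ acquires a factor $t^{-1}$, and $D_k$ acquires a factor $t^{-kNS_k}$. So the form on $\mathcal Z$ is $t^{-N(1/3-S_k)}$ times the form on the product. By (7.1),
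$$A_{\mathcal B_1}(w)=A_{\mathcal Z,\mathcal B+X_0^N}(\tilde w)+\xi N\big(\tfrac13-S_k\big)>0.$$
This contradiction proves Theorem 1.4. ∎
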